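\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,cite}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Exp}{{\rm Exp}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\la}{\langle}
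\newcommand{\ra}{\rangle}

\begin{document}

\title{Wightman fields for the affine Toda theories of type $A$.\\ Energy bounds, locality and factorized scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The S-matrix of the $A_{N-1}^{(1)}$ affine Toda theory has bound state poles for $N\ge3$, and double poles as well for $N\ge4$. Explicit form factors are known for this S-matrix, but it has been an open problem whether they define a quantum field theory. We solve this problem for all $N\ge 3$ and all couplings. We prove that the exponential fields obey polynomial energy bounds, so that the form factor series of all their correlation functions converge as tempered distributions. The fields satisfy the Wightman axioms, and the resulting theory is asymptotically complete and has the prescribed S-matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

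In \cite{HR19}, Halln\"as and Ruijsenaars proved factorized asymptotics for the eigenfunctions of the hyperbolic relativistic Calogero-Moser systems by exploiting a recursion in the particle number. They move contours across poles one by one. The residues are functions of the same kind with fewer particles, and they end in the factorized plane waves. What is left over is controlled by an inequality for the energy of positive and negative charges on a line.

The purpose of this paper is to solve a problem in quantum field theory, where we likewise move contours across poles one by one. The form factor program \cite{Sm92} starts from a factorizing S-matrix and produces candidates for the matrix elements of local fields. Correlation functions are then infinite series of singular integrals, and one has to show that these converge and define a local theory. We do this for the $A_{N-1}^{(1)}$ affine Toda theories.

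To describe our results, we first recall the scattering data \cite{AFZ79,BCDS90}. Throughout the paper we fix $N\ge3$ and a coupling $B\in(0,1)$, and we put $\ka\equiv\pi/N$. There are particle species $a=1,\ldots,N-1$, with antiparticles $\bar a\equiv N-a$ and momenta
\be
p_a(\te)\equiv m_a(\cosh\te,\sinh\te),\qquad m_a\equiv\sin(a\ka)/\sin\ka\ge1 .
\ee
The scattering functions are
\be\label{R}
S_{11}(t)\equiv\frac{R(t+i\ka)}{R(t-i\ka)},\qquad R(t)\equiv\frac{\cosh t-\cos\ka}{\cosh t-\cos(\ka(1-2B))},
\ee
\be\label{Sab}
S_{ab}(t)\equiv\prod_{j=1}^a\prod_{l=1}^bS_{11}\big(t+i\ka(2j-a)-i\ka(2l-b)\big).
\ee
For $b\le N-2$ the function $S_{1b}$ has a pole at $t=i\ka(b+1)$, which signals the bound state $b+1$. For $N\ge4$ there are also double poles of Coleman-Thun type \cite{CoT78}, for instance that of $S_{22}$ at $t=2i\ka$.

We write $\alpha=(a,\te)$ for a particle, $\bar\alpha=(\bar a,\te)$ for its antiparticle and $\ba=(\alpha_1,\ldots,\alpha_n)$ for a list of particles. Integrals over $\alpha$ include the sum over $a$. The Hilbert space $\cH=\oplus_{n\ge0}\cH_n$ is the Fock space of wave functions $\la\ba|w\ra$, with squared norm $\sum_n\frac1{n!}\int d\ba\,|\la\ba|w\ra|^2$, subject to the exchange relation
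\be\label{ex}
|\ldots,\alpha,\alpha',\ldots\ra=S(\alpha,\alpha')|\ldots,\alpha',\alpha,\ldots\ra,\qquad S(\alpha,\alpha')\equiv S_{aa'}(\te-\te').
\ee
A square-integrable function $\Psi$, symmetric or not, determines the vector $\int d\ba\,\Psi(\ba)|\ba\ra$, which we also denote by $\Psi$. The vacuum is $\Omega\in\cH_0$. Boosts translate all rapidities, and the translation $U(x)$ is multiplication by $e^{iP\cdot x}$, where $P=\sum_jp_{a_j}(\te_j)$. We set $H\equiv P^0$ and $\cD^\infty\equiv\cap_kD(H^k)$.

The form factors of the normalized exponential fields were found by Lukyanov \cite{Lu97}, see also \cite{BK03}. They depend on a parameter
\be
\nu\in X\equiv\{\nu\in(\C^*)^N\mid\nu_1\cdots\nu_N=1\},
\ee
whose logarithm is an affine function of the exponent. The exponent zero corresponds to $\nu^0_s\equiv\exp(i\ka(N+1-2s))$. We study these form factors in Section \ref{Sec2}. By the usual crossing rules they define sesquilinear forms $V_\nu$ on $\cH$.

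Our first principal result, Theorem \ref{Thm:bound}, is the energy bound
\be\label{Hb}
\|(1+H)^{-K}V_\nu(1+H)^{-K}\|<\infty,\qquad K=K(\nu).
\ee
It implies convergence of the form factor series of all correlation functions (Corollary~\ref{Cor:series}). The second is Theorem \ref{Thm:loc}, which says that the fields commute at spacelike distances. Finally, we compute all scattering states in Theorem \ref{Thm:scat}. The outcome is an asymptotically complete Wightman theory with S-matrix \eqref{Sab}. We make no comparison with a functional integral, and we do not treat the other Dynkin types.

The two ingredients of our proof take the following form. A particle is represented by a sum of configurations of positive and negative charges, and their interaction is a positive definite kernel. At $\nu=\nu^0$ a recursion on residues shows that only the plane-wave terms survive. This turns positivity into an isometry from $\cH$ to an auxiliary Fock space, and \eqref{Hb} is deduced from the Schwarz inequality in that space. For locality we shift the contour of a single particle of species $1$. Such a particle meets only simple poles, so the double poles never need to be analyzed.

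We conclude this introduction with earlier work. For S-matrices without poles in the physical strip, Lechner constructed local observables by operator-algebraic methods \cite{Le08,AL17}. Bostelmann and Cadamuro controlled the form factor expansions of smeared fields in the Ising model \cite{BC19}. For the sinh-Gordon model ($N=2$, no bound states), Kozlowski proved convergence of the spacelike two-point series \cite{Ko23}. Kozlowski and Simon derived its multi-point series \cite{KS25a}, and verified the Wightman axioms assuming that these converge \cite{KS25b}. In the presence of bound states there are locality arguments that disregard convergence \cite{Sm92,BFK06}. Cadamuro and Tanimoto constructed wedge-local fields that commute weakly, in particular for the present models \cite{CT15,CT17}. To our knowledge, the literature contains no construction of a local theory with the S-matrix \eqref{Sab} for any $N\ge3$.

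Several of our tools are borrowed. The free field representation comes from angular quantization \cite{Lu95,Lu97,BL98}, where it is used heuristically to embed the particle states in an auxiliary space. The cancellation of poles in Section \ref{Sec2} is the one familiar from deformed $W$-algebras \cite{AKOS96,FF96}. The operator $\Theta$ in Section \ref{Sec4} is a version of the Cadamuro-Tanimoto field, and the complex boost in Lemma \ref{Lem:vac} is that of Bisognano and Wichmann \cite{BW75}.

\section{Form factors}\label{Sec2}

Let ${\cal I}$ be the adjacency matrix of the path with vertices $1,\ldots,N-1$. Its eigenvalues are $2\cos j\ka$, $j=1,\ldots,N-1$. Hence the matrix
\be
G(\lambda)\equiv\frac{\cosh\ka\lambda-\cosh(\ka(1-2B)\lambda)}{\lambda\sinh\pi\lambda}\,(2\cosh\ka\lambda-{\cal I})^{-1},\qquad\lambda\in\R,
\ee
is real, even in $\lambda$ and positive definite, and
\be\label{Gb}
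\|G(\lambda)\|\le Ce^{-\pi|\lambda|},\qquad\|G(\lambda)^{-1}\|\le C\cosh2\pi\lambda .
\ee
The minimal form factors are
\be\label{F}
F_{ab}(t)\equiv\exp\Big(-\int_\R d\lambda\,G_{ab}(\lambda)e^{i\lambda(t-i\pi)}\Big),\qquad0<\im t<2\pi .
\ee
They satisfy
\be\label{Fsym}
F_{ab}=F_{ba}=F_{\bar a\bar b},\qquad F_{ab}(2\pi i-t)=F_{ab}(t),\qquad\overline{F_{ab}(t)}=F_{ab}(-\bar t\,).
\ee
We integrate the identity $\int_\R d\lambda\,e^{i\lambda t}\sinh(\varphi\lambda)/\sinh(\pi\lambda)=\sin\varphi/(\cosh t+\cos\varphi)$ over $\varphi$ from $\ka(1-2B)$ to $\ka$. With $F_{0b}=F_{Nb}=1$, this gives
\be\label{Feq}
F_{ab}(t+i\ka)F_{ab}(t-i\ka)=R(t)^{\delta_{ab}}F_{a-1,b}(t)F_{a+1,b}(t).
\ee
Therefore $F_{ab}$ extends meromorphically to $\C$, with zeros and poles only on the imaginary axis, and $F_{ab}\to1$ as $\re t\to\pm\infty$, uniformly in horizontal strips. It is holomorphic near the closed strip $0\le\im t\le2\pi$. The only zeros in that strip are simple zeros of $F_{aa}$ at $0$ and $2\pi i$. Since $F_{aa}>0$ on $i(0,2\pi)$, we can define positive constants
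\be\label{ca}
c_a\equiv\big(iF_{aa}'(0)/2\pi\big)^{1/2}=c_{\bar a},\qquad c_N\equiv1 .
\ee

A \emph{monomial} is a finite product of commuting symbols $Y_s(\zeta)^{\pm1}$, with $1\le s\le N-1$ and $\zeta\in\C$. We put $Y_0=Y_N=1$, and we call $\im\zeta$ the \emph{height} of $Y_s(\zeta)$. A pairing and an involution on monomials are obtained by extending
\be
(Y_s(\zeta)|Y_{s'}(\zeta'))\equiv F_{ss'}(\zeta-\zeta'),\qquad Y_s(\zeta)^*\equiv Y_s(\bar\zeta+i\pi)^{-1}
\ee
multiplicatively. By \eqref{Fsym} we have $\overline{(M|M')}=(M'^*|M^*)$.

For $1\le s\le N$ and $I=\{s_1<\cdots<s_a\}\subset[1,N]$, we introduce
\be\label{La}
\La_s(\te)\equiv\frac{Y_s(\te+i\pi/2-i\ka(s-1))}{Y_{s-1}(\te+i\pi/2-i\ka s)},\qquad M_I(\te)\equiv\prod_{l=1}^a\La_{s_l}\big(\te+i\ka(2l-a-1)\big).
\ee
After cancellations this reads
\be\label{MI}
M_I(\te)=\prod_{s=1}^{N-1}Y_s(\te+i\pi/2-i\ka d_s)^{\mu_s},\quad\mu_s=1_I(s)-1_I(s+1),\quad d_s=s+a-2|I\cap[1,s]| .
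\ee
In particular $M_{[1,N]}=1$. For $1\le a\le N-1$ we call
\be
M_{[1,a]}(\te)=Y_a(\te+i\pi/2),\qquad M_{[\bar a+1,N]}(\te)=Y_{\bar a}(\te-i\pi/2)^{-1}
\ee
the \emph{highest} and the \emph{lowest} monomial of species $a$. All other $M_I$ have $1\le d_s\le N-1$. Passing to the complement $I^c$ replaces $(\mu_s,d_s)$ by $(-\mu_s,N-d_s)$, so that
\be\label{Mstar}
M_I(\te)^*=M_{I^c}(\bar\te+i\pi).
\ee

\begin{lemma}\label{Lem:pair}
Letting $|I|=a$, $J=\{s_1<\cdots<s_b\}$ and $t=\te-\te'$, we have
\be\label{MM}
(M_I(\te)|M_J(\te'))=F_{ab}(t)\rho_{IJ}(t)=S_{ab}(t)\,(M_J(\te')|M_I(\te)),
\ee
where $\rho_{IJ}(t)=\rho_{JI}(-t)$ is rational in $e^t$ and tends to $1$ as $\re t\to\pm\infty$. Moreover,
\be\label{rho1}
\rho_{\{s\}J}(t)=\begin{cases}1,&s\in J,\\ 1/R(t-i\ka(2k-b)),&s\notin J,\ \ k=|J\cap[1,s]|,\end{cases}
\ee
and with $\te'_l\equiv\te'+i\ka(2l-b-1)$ we have
\be\label{rho2}
\rho_{IJ}(t)=\prod_{l=1}^b\rho_{I\{s_l\}}(\te-\te_l'),\qquad b\le a .
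\ee
\end{lemma}

\begin{proof}
Set $A_s(\zeta)=Y_s(\zeta+i\ka)Y_s(\zeta-i\ka)/Y_{s-1}(\zeta)Y_{s+1}(\zeta)$. By \eqref{Feq}, its pairing with $Y_{s'}(\zeta')$ equals $R(\zeta-\zeta')^{\delta_{ss'}}$ in either order. Also,
\be
\La_{s+1}(\te)=\La_s(\te)/A_s(\te+i\pi/2-i\ka s).
\ee
Thus $M_I/M_{[1,a]}$ is a product of factors $A_s^{\pm1}$. This gives the first equality in \eqref{MM} and the stated properties of $\rho_{IJ}$.

Raising $s$ and $s'$ step by step, we find that $\rho_{\{s\}\{s'\}}(t)$ equals $1$ for $s=s'$, $1/R(t+i\ka)$ for $s<s'$, and $1/R(t-i\ka)$ for $s>s'$. Now multiply these factors over the constituents $\La_{s_l}(\te'_l)$ of $M_J(\te')$, and divide by the result for the highest monomials. This yields \eqref{rho1}. In the same way we get \eqref{rho2}, since for $I=[1,a]$, $J=[1,b]$ and $b\le a$ all factors on its right-hand side equal $1$.

Finally, pairing $M_{[1,N]}=1$ with $\La_1$ gives
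\be
\prod_{l=0}^{N-1}F_{11}(t+2i\ka l)=\prod_{l=1}^{N-1}R(t+i\ka(2l-1)).
\ee
Comparing this at $t$ and $t+2i\ka$ and using $F_{11}(t+2\pi i)=F_{11}(-t)$, we obtain $F_{11}(t)=S_{11}(t)F_{11}(-t)$. This proves the second equality in \eqref{MM} for $a=b=1$. The general case follows from \eqref{La} and \eqref{Sab}.
\end{proof}

A \emph{multiplier} is a tuple $y=(y_1,\ldots,y_{N-1})$ of holomorphic functions without zeros. We write $y[M]$ for the result of replacing each $Y_s(\zeta)$ in $M$ by $y_s(\zeta)$. Putting $\ep\equiv\ka/6$, we call $y$ \emph{admissible} if all $y_s^{\pm1}$ are holomorphic and bounded for
\be\label{adm}
-\pi/2-\ep/2\le\im\zeta\le\pi/2+\ka+2\ep .
\ee
With $\nu_I\equiv\prod_{s\in I}\nu_s$, we define
\be\label{cF}
\cF^y_\nu(\ba)\equiv\sum_{|I_1|=a_1,\ldots,|I_n|=a_n}\ \prod_{j=1}^nc_{a_j}\nu_{I_j}\,y[M_{I_j}(\te_j)]\prod_{i<j}(M_{I_i}(\te_i)|M_{I_j}(\te_j)),
\ee
and $\cF^y_\nu=1$ for $n=0$. For $y=1$ these are the form factors $\cF_\nu$ of \cite{Lu97}, up to normalization. By \eqref{MM}, the function $\cF_\nu^y$ obeys the exchange relation \eqref{ex}, and
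\be
\cK^y_\nu(\ba)\equiv\cF^y_\nu(\ba)\Big/\prod_{i<j}F_{a_ia_j}(\te_i-\te_j)
\ee
is symmetric in the particles.

We also note \emph{charge conjugation}. The relabeling $Y_s\to Y_{N-s}$ preserves the pairing and takes $M_I$ to $M_{I'}$, where $I'=\{N+1-s\mid s\notin I\}$. If $\nu_s$ is replaced by $1/\nu_{N+1-s}$, it preserves the weights too. Hence whatever we prove for all $\nu$ stays true when every species is replaced by its antiparticle.

Next we describe the poles met by a particle of species $1$. Let $r\equiv i(\cos(\ka(1-2B))-\cos\ka)/\sin\ka\ne0$. The function $1/R$ has simple poles at $\pm i\ka$ with residues $\pm r$. Thus for $s\notin J$ the poles of $\rho_{\{s\}J}(\te-\te')$ are the $2\pi i$-translates of
\be\label{pp}
\te=\te'_k\quad(\text{residue }-r),\qquad\te=\te'_{k+1}\quad(\text{residue }r).
\ee
Here $k=|J\cap[1,s]|$, and we allow $0\le l\le b+1$ in $\te_l'$. We call \eqref{pp} the \emph{principal} poles.

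\begin{lemma}\label{Lem:res}
In the sum \eqref{cF} with adjacent particles $(1,\te)$ and $(b,\te')$, the residues at the principal poles $\te=\te'_l$, $1\le l\le b$, cancel in pairs. The principal pole $\te=\te'_{b+1}$ contributes the residue
\be\label{res}
rF_{1b}(i\ka(b+1))\frac{c_1c_b}{c_{b+1}}\,\cF_\nu^y(\ldots,(b+1,\te'+i\ka),\ldots),
\ee
where the particle $(b+1,\cdot)$ is to be deleted if $b=N-1$. Likewise, the principal pole $\te=\te'_0$ of $\cK^y_\nu$ contributes a multiple of $\cF^y_\nu(\ldots,(b+1,\te'-i\ka),\ldots)$.
\end{lemma}

\begin{proof}
Let $1\le l\le b$, and put $s_0=0$, $s_{b+1}=N+1$. The pole $\te=\te_l'$ has residue $r$ for $s_{l-1}<s<s_l$, and residue $-r$ for $s_l<s<s_{l+1}$. Swapping $s$ and $s_l$ is a bijection between these two sets of terms. At $\te=\te'_l$ it changes neither $\nu_s\nu_J$ nor the monomial $\La_s(\te)M_J(\te')$, and hence none of the remaining factors.

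The pole $\te'_{b+1}$ occurs for $s>s_b$, and there $\La_s(\te)M_J(\te')=M_{J\cup\{s\}}(\te'+i\ka)$. The pole $\te'_0$ occurs for $s<s_1$, and there the product is $M_{J\cup\{s\}}(\te'-i\ka)$. In both cases each set of size $b+1$ arises once.
\end{proof}

\begin{proposition}\label{Prop:reg}
Letting $y$ be admissible, the function $\cF^y_\nu$ is holomorphic and bounded in a tube around the set
\be\label{tube}
0\le\im\te_1\le\ka,\qquad\te_2,\ldots,\te_n\in\R .
\ee
The bound depends on $y$ only through the bounds for $y_s^{\pm1}$.
\end{proposition}

\begin{proof}
In a thin tube the terms of \eqref{cF} are singular only on hyperplanes $\te_i-\te_j\in i\ka\Z$, cf.~\eqref{rho1}--\eqref{rho2}. It suffices to remove the singularity at points where the other rapidities have different real parts. There we can make the two particles adjacent, and absorb their pairings with the other monomials in $y$. The principal part depends on finitely many derivatives of the resulting functions $\log y_s$ at finitely many points, so we may take $y$ entire. It remains to show that $\cK_\nu^y((a,\te),(b,\te'))$ is holomorphic for $|\im(\te-\te')|<2\ka$. By symmetry we may assume $b\le a$.

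For the pair of species $(1,a)$, Lemma \ref{Lem:res} gives holomorphy for $|\im(\te-\te')|<\ka(a+1)$. Indeed, this strip contains only principal poles with $1\le l\le a$. It follows that
\be\label{string}
\cK^y_\nu\big((a,\te),(1,t_1),\ldots,(1,t_b)\big)\prod_{l=1}^{b-1}(t_{l+1}-t_l-2i\ka)
\ee
is holomorphic near $t_l=\te'_l$ when $|\im(\te-\te')|<2\ka$, since then $|\im(\te-\te_l')|<\ka(b+1)\le\ka(a+1)$. At $t_l=\te'_l$ only the terms with $s_1<\cdots<s_b$ survive. Their mutual factors give a nonzero constant that does not depend on $s_1,\ldots,s_b$. By \eqref{rho2}, the value of \eqref{string} is therefore a nonzero multiple of $\cK_\nu^y((a,\te),(b,\te'))$, which proves holomorphy.

Each term of \eqref{cF} is bounded at a fixed distance from the hyperplanes. On a complex line in the direction $(1,2,\ldots,n)$ through a given point, we can choose a small circle around that point which keeps such a distance. The maximum principle now gives the bound.
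\end{proof}

\begin{proposition}\label{Prop:van}
We have $\cF_{\nu^0}(\ba)=0$ for all $n\ge1$.
\end{proposition}

\begin{proof}
The $\nu^0_s$ are the roots of $z^N+(-1)^N$, so their elementary symmetric functions $e_b(\nu^0)$ vanish for $1\le b\le N-1$. We first treat $k$ particles of species $1$ together with one particle $(b,\te')$, by induction on $k$ and for all $b$ at once. For $k=0$ the form factor is $c_be_b(\nu^0)=0$.

Let $k\ge1$. The function $\cK_{\nu^0}$ is rational in $e^{\te'}$, and its limits for $\re\te'\to\pm\infty$ are multiples of $e_b(\nu^0)=0$. By periodicity we need only inspect principal poles, and by Lemma \ref{Lem:res} only those with $l=0$ and $l=b+1$ remain.

For $b\le N-2$ their residues vanish by the induction assumption. For $b=N-1$ the two poles agree modulo $2\pi i$. If $k\ge2$, both contributions are multiples of the form factor of $k-1$ particles of species $1$, and so they vanish. If $k=1$, they are $\pm r$ times the same constant and cancel. Thus $\cK_{\nu^0}$ has no poles and is zero.

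In particular the form factors with all species equal to $1$ vanish. By \eqref{res}, every other form factor is an iterated residue of these.
\end{proof}

\section{Energy bounds}\label{Sec3}

Let $\fh$ be the Hilbert space of functions $v:\R\to\C^{N-1}$ with inner product $\la v,v'\ra=\int d\lambda\,\bar v^{\,t}Gv'$. The bosonic Fock space over $\fh$ contains the exponential vectors, which satisfy $\la\Exp\,v,\Exp\,v'\ra=e^{\la v,v'\ra}$.

For $|\im\zeta|<\pi/2$, let $v(Y_s(\zeta))\in\fh$ be $e^{-i\lambda\zeta}$ times the $s$-th unit vector. We extend this to monomials by $v(MM')=v(M)+v(M')$. Then \eqref{F} says that
\be
\exp\la v(M),v(M')\ra=(M^*|M').
\ee
For monomials with all heights in $(-\pi/2,\pi/2)$ we set
\be
[M_1,\ldots,M_n]\equiv\prod_{i<j}(M_i|M_j)\cdot\Exp\Big(\sum_jv(M_j)\Big).
\ee
The inner product of $[M'_1,\ldots,M'_m]$ and $[M_1,\ldots,M_n]$ is the product of all pairings in the ordered list
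\be\label{list}
M'^*_m,\ldots,M'^*_1,M_1,\ldots,M_n .
\ee

For real $\te$, the highest and lowest monomials lie on the boundary of the allowed strip. For small $\eta>0$ we therefore let $M_I^\eta(\te)$ be $M_I(\te-i\eta)$ if $M_I$ is highest, $M_I(\te+i\eta)$ if it is lowest, and $M_I(\te)$ otherwise. For distinct real $\te_j$ we define
\be
Z^\eta_\nu(\ba)\equiv\sum_{|I_j|=a_j}\prod_jc_{a_j}\nu_{I_j}\cdot[M^\eta_{I_1}(\te_1),\ldots,M^\eta_{I_n}(\te_n)] .
\ee
Finally, we put $\nu^*_s\equiv1/\bar\nu_s$.

\begin{lemma}\label{Lem:kernel}
On the set where the $\te'_i$ are distinct and the $\te_j$ are distinct, the limit
\be\label{V}
\la\ba'|V_\nu|\ba\ra\equiv\lim_{\eta,\eta'\downarrow0}\la Z^{\eta'}_{\nu^*}(\ba'),Z^\eta_\nu(\ba)\ra
\ee
exists as a distribution and obeys \eqref{ex} on both sides. It is a sum over all ways of matching some of the $\alpha_i'$ with equally many $\alpha_j$. When the $k$ matched pairs have been brought to the first $k$ places of both lists by \eqref{ex}, the corresponding term is
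\be\label{cross}
\prod_{j=1}^k\delta_{a'_ja_j}\delta(\te'_j-\te_j)\cdot\cF_\nu(\bar\alpha'_m+i\pi-i0,\ldots,\bar\alpha'_{k+1}+i\pi-i0,\alpha_{k+1},\ldots,\alpha_n).
\ee
Here the shifts act on the rapidities.
\end{lemma}

\begin{proof}
By \eqref{list} and \eqref{Mstar}, the inner product at $\eta=\eta'=0$ is term by term the meromorphic function in \eqref{cross} with $k=0$. All pairings converge smoothly, except those between particles $\alpha_i'$ and $\alpha_j$ of the same species $a$ whose monomials are both highest or both lowest. With $t=\te_i'-\te_j$, these two pairings converge to
\be
1/F_{aa}(t+i0)\qquad\text{and}\qquad1/F_{aa}(-t+i0),
\ee
respectively. Near a given point, each variable occurs in at most one singular factor. Hence the limit exists, and \eqref{ex} follows from \eqref{MM}.

The second singular factor is a boundary value from $\im t<0$. For the first one, \eqref{ca} gives
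\be
c_a^2/F_{aa}(t+i0)=c_a^2/F_{aa}(t-i0)+\delta(t).
\ee
Consider the $\delta$-term, moving the two particles to the first places by \eqref{ex}. Their monomials are then adjacent in \eqref{list}, and at $t=0$ they are inverse to each other. So are their weights $\nu_{I^c}$ and $\nu_I$. Consequently they drop out of all other factors. Doing this for each singular factor, we obtain \eqref{cross}.
\end{proof}

Formula \eqref{cross} is the crossing rule of the form factor program, so $V_\nu$ is the form which that program attaches to $\cF_\nu$. It is defined on the space $\cD_0$ spanned by smooth compactly supported functions $\Psi(\ba)$ that vanish near all diagonals $\te_i=\te_j$. This space is a core for every power of $H$. Clearly $V_\nu$ is boost invariant, and its adjoint form is $V_{\nu^*}$.

Let $X_1$ be the torus $\{\nu\in X\mid\nu=\nu^*\}$, and let $J$ be the antiunitary map given by
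\be
J|\alpha_1,\ldots,\alpha_n\ra=|\bar\alpha_n,\ldots,\bar\alpha_1\ra .
\ee

\begin{corollary}\label{Cor:iso}
Letting $\nu\in X_1$ and $\Psi\in\cD_0$, the limit $Z_\nu\Psi\equiv\lim_{\eta\downarrow0}\int d\ba\,\Psi(\ba)Z^\eta_\nu(\ba)$ exists in norm. We have
\be\label{ZZ}
\la\Phi,V_\nu\Psi\ra=\la Z_\nu\Phi,Z_\nu\Psi\ra,\qquad JV_\nu J=V_\nu .
\ee
Moreover, $V_{\nu^0}=1$, so that $Z_{\nu^0}$ is an isometry.
\end{corollary}

\begin{proof}
Since \eqref{V} is a joint limit in $\eta$ and $\eta'$, the family is Cauchy, and the first identity follows. The antiunitary map $v(\lambda)\mapsto-\overline{v(-\lambda)}$ on $\fh$ takes $v(M_I^\eta(\te))$ to $v(M^\eta_{I^c}(\te))$. Its second quantization takes $Z_\nu^\eta(\alpha_1,\ldots,\alpha_n)$ to $Z^\eta_\nu(\bar\alpha_n,\ldots,\bar\alpha_1)$, whence the second identity.

For $\nu=\nu^0$, Proposition \ref{Prop:van} leaves only the complete matchings in \eqref{cross}. Their sum is the inner product of $\cH$.
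\end{proof}

We proceed to compare $V_\nu$ with $V_{\nu^0}$. For $\phi\in\fh$, the Weyl operator $W(\phi)$ is unitary and satisfies
\be\label{W}
e^{\|\phi\|^2/2}\la\Exp\,v',W(\phi)\Exp\,v\ra=e^{\la v',v\ra-\la\phi,v\ra+\la v',\phi\ra}.
\ee
Thus it inserts the multiplier $y_s(\zeta)=\exp(-\la\phi,v(Y_s(\zeta))\ra)$ on the right, and $1/\bar y$ on the left. A constant positive multiplier would simply change $\nu$, but it does not come from a vector in $\fh$. We shall cut it off at large rapidities. The cutoff cannot be exact on any interval, since $y$ is analytic, so we remove it afterwards by polynomial extrapolation.

\begin{theorem}\label{Thm:bound}
For each compact subset of $X$ there are constants $K$ and $C$ such that
\be\label{Vb}
|\la\Phi,V_\nu\Psi\ra|\le C\|(1+H)^K\Phi\|\,\|(1+H)^K\Psi\|
\ee
for all $\nu$ in this subset and all $\Phi,\Psi\in\cD_0$.
\end{theorem}

\begin{proof}
We first take unit vectors $\Phi\in\cH_m\cap\cD_0$ and $\Psi\in\cH_n\cap\cD_0$, supported where the energy is at most $E\ge1$. Then $m,n\le E$, and all rapidities in the supports satisfy $\cosh\te\le E$. In this proof, constants $C$ depend only on $N$ and $B$. We parametrize $X$ by
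\be
\nu_s(t)=\nu_s^0e^{t_s-t_{s-1}},\qquad t\in\C^{N-1},\quad t_0=t_N=0,
\ee
so that $\nu_I(t)=\nu_I^0\exp(\sum_s\mu_st_s)$, cf.~\eqref{MI}.

Let $t$ be real, and put $|t|=\max_s|t_s|$. For $0<\sigma\le\sigma_0\equiv e^{-|t|}E^{-2}$, consider the multiplier
\be\label{ycut}
y_s(\zeta)=\frac{e^{t_s}+\sigma\cosh(\zeta/4)}{1+\sigma\cosh(\zeta/4)} .
\ee
By Lemma \ref{Lem:A1} it comes from a vector $\phi_\sigma\in\fh$ with
\be\label{phib}
\|\phi_\sigma\|^2\le C|t|^2(1+|t|+\log(1/\sigma)).
\ee

To clear denominators, we put $\zeta_d=\te+i\pi/2-i\ka d$ and
\be
Q_\sigma(\te)=\prod_{s=1}^{N-1}\prod_{d=0}^N\big(1+\sigma\cosh(\zeta_d/4)\big)\big(1+\sigma e^{-t_s}\cosh(\zeta_d/4)\big).
\ee
By \eqref{MI}, each function $Q_\sigma(\te)\,y[M_I(\te)]^{\pm1}$ is a polynomial in $\sigma$ of degree at most $2N^2$. Its value at $\sigma=0$ is $\exp(\pm\sum_s\mu_st_s)$.

Let $\Phi_\sigma$ and $\Psi_\sigma$ arise from $\Phi$ and $\Psi$ by multiplying with $Q_\sigma$ in each rapidity. Their norms are at most $(1+1/E)^{2N^2E}\le C$. By \eqref{W} and the proof of Lemma \ref{Lem:kernel},
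\be
q(\sigma)\equiv e^{\|\phi_\sigma\|^2/2}\la Z_{\nu^0}\Phi_\sigma,W(\phi_\sigma)Z_{\nu^0}\Psi_\sigma\ra
\ee
is a polynomial in $\sigma$ of degree at most $D=4N^2E$, and its constant term is $\la\Phi,V_{\nu(t)}\Psi\ra$. Since $Z_{\nu^0}$ is isometric and $W(\phi_\sigma)$ is unitary, we have $|q(\sigma)|\le Ce^{\|\phi_\sigma\|^2/2}$. Using \eqref{phib} on $[\sigma_0/4D^2,\sigma_0]$ and then Lemma \ref{Lem:A2}, we infer
\be\label{treal}
|\la\Phi,V_{\nu(t)}\Psi\ra|\le\exp\Big(C\log(2E)\sum_s\cosh(t_s/8)\Big),\qquad t\in\R^{N-1}.
\ee

Now $\la\Phi,V_{\nu(t)}\Psi\ra$ is a Laurent polynomial in the $e^{t_s}$. By Lemma \ref{Lem:A3}, the bound \eqref{treal} extends to complex $t$, with $C\to2C$ and $t_s\to\re t_s$ on the right. Hence
\be
|\la\Phi,V_\nu\Psi\ra|\le(2E)^{K_0},
\ee
with $K_0$ uniform on compact subsets of $X$.

General vectors in $\cD_0$ can be decomposed by particle number and by a smooth dyadic partition of unity in the energy. At energy $E$ there are at most $E+1$ particle numbers. Summing the pieces, we get \eqref{Vb} with $K=K_0+2$.
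\end{proof}

Thus $V_\nu$ extends to a form on $D(H^K)$, which is holomorphic in $\nu$. For $\nu\in X_1$, the map $Z_\nu$ extends continuously to $D(H^K)$ by \eqref{ZZ}. For a Schwartz function $f$ on $\R^2$ we set
\be
V_\nu(f)\equiv\int dx\,f(x)U(x)V_\nu U(-x).
\ee
We denote the projection onto $\cH_n$ by $\Pi_n$.

\begin{corollary}\label{Cor:series}
The fields $V_\nu(f)$ are Poincar\'e covariant operator-valued tempered distributions with invariant domain $\cD^\infty$, and $V_\nu(f)^*\supset V_{\nu^*}(\bar f)$. For any such fields $V_1,\ldots,V_k$, the form factor series
\be\label{series}
\sum_{n_1,\ldots,n_{k-1}\ge0}\la\Omega,V_1(f_1)\Pi_{n_1}V_2(f_2)\cdots\Pi_{n_{k-1}}V_k(f_k)\Omega\ra
\ee
converges absolutely to $\la\Omega,V_1(f_1)\cdots V_k(f_k)\Omega\ra$. For every $L$, its terms are bounded by $\prod_j(1+n_j)^{-L}$ times a product of Schwartz seminorms of the $f_j$.
\end{corollary}

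\begin{proof}
We argue as in \cite{FH81}. As forms, $[H,V_\nu(f)]=V_\nu(i\partial_0f)$. Commuting $(1+H)^{L+K}$ to the right and using \eqref{Vb}, we obtain
\be
\|(1+H)^LV_\nu(f)w\|\le C_L\sum_{l\le L+K}\|\partial_0^lf\|_1\,\|(1+H)^{L+2K}w\| .
\ee
Together with $\|\Pi_n(1+H)^{-L}\|\le(1+n)^{-L}$, this gives the assertions.
\end{proof}

\section{Locality}\label{Sec4}

Until the last step of the proof of Theorem \ref{Thm:loc}, we take $\nu\in X_1$. Our plan is to show that a product of two fields still obeys a crossing relation for a single particle of species $1$, and that this relation forces the commutator to vanish.

We use two classes of entire functions $\xi$. The class $\cE$ consists of those that decay faster than any exponential in every horizontal strip. For the larger class $\cE_+$ this is required only for $0\le\im\te\le\pi$. Both classes are stable under
\be
\xi\mapsto\xi^*,\qquad\xi^*(\te)\equiv\overline{\xi(\bar\te+i\pi)} .
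\ee
If $x$ lies in the wedge ${\cal W}\equiv\{x^1>|x^0|\}$, then $|e^{-ip_a(\te)\cdot x}|\le1$ for $0\le\im\te\le\pi$. Hence $\cE_+$ is stable under multiplication by $e^{-ip_1\cdot x}$, $x\in{\cal W}$.

For $\alpha=(a,\te)$ we put $\alpha^+\equiv(a+1,\te+i\ka)$. This particle is to be deleted from any list if $a=N-1$. We write $\ba^{(j)}$ for the list $\ba$ without $\alpha_j$, and $S_j(\ba)\equiv\prod_{l<j}S(\alpha_l,\alpha_j)$. For a function $u$ on lists that obeys \eqref{ex}, we define
\be\label{D}
(D_\xi u)(\ba)\equiv\int_\R d\te\,\xi(\te)u((1,\te),\ba)+\sum_j\gamma_{a_j}\,\xi(\te_j+i\ka(a_j+1))S_j(\ba)\,u(\alpha_j^+,\ba^{(j)}),
\ee
where
\be
\gamma_b\equiv-2\pi i\,rF_{1b}(i\ka(b+1))c_1c_b/c_{b+1}>0 .
\ee
We call the integral the \emph{direct} term. The summands with $a_j\le N-2$ are the \emph{fusion} terms, and those with $a_j=N-1$ the \emph{contact} terms. The charge conjugate of $D_\xi$ is denoted by $\tilde D_\xi$.

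Let $\cF^y_{\nu,s}(\te;\ba)$ be the part of $\cF_\nu^y((1,\te),\ba)$ whose first monomial is $\La_s(\te)$. We now give each of these parts its own contour.

\begin{lemma}\label{Lem:shift}
Letting $y$ be admissible, $\xi\in\cE$, and $\te_1,\ldots,\te_n$ real and distinct, we have
\be\label{shift}
\sum_{s=1}^N\int_{\R+i(\ka s+\ep)}d\te\,\xi(\te)\cF^y_{\nu,s}(\te;\ba)=(D_\xi\cF^y_\nu)(\ba).
\ee
On these contours the heights in $\La_s(\te)$ lie in $[\pi/2+\ep,\pi/2+\ka+\ep]$.
\end{lemma}

\begin{proof}
We move the contours down to $\R+i\ep$, one at a time. The heights stay in the range \eqref{adm}, and the factors $F_{1a_j}$ are regular. So we only meet poles of the functions $\rho_{\{s\}J}(\te-\te_j)$.

Let $b=|J|$ and $k=|J\cap[1,s]|$. The principal poles have imaginary parts $\ka(2k-b\pm1)$. Since $s\notin J$, we have $k\le s-1$, $k\le b$ and $b-k\le N-s$. Therefore
\be
2k-b+1\le s,\qquad2k-b-1+2N\ge s+2 .
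\ee
It follows that the poles we cross are exactly the principal poles with positive imaginary part.

In particular, the two members of a canceling pair in Lemma \ref{Lem:res} are crossed together or not at all. For each $j$ only the pole $\te=\te_j+i\ka(a_j+1)$ remains. Moving $\alpha_j$ to the first place and using \eqref{res}, we get the $j$-th summand of \eqref{D}. The integrals over $\R+i\ep$ add up to that of $\xi\cF^y_\nu$, whose contour can be moved to $\R$ by Proposition \ref{Prop:reg}.
\end{proof}

We also need analytic wave functions. Choose a nonzero polynomial $\Delta(t)$ in $e^t$ whose zeros cancel all poles in $|\im t|\le2\ka$ of the functions $S_{ab}(t)$ and $F_{ab}(t)\rho_{IJ}(t)$. Let $\cA$ be spanned by the functions
\be
\Psi(\ba)=\Psi_0(\ba)\prod_{i<j}\Delta(\te_i-\te_j),
\ee
where $\Psi_0$ is holomorphic for $-3\ka/2\le\im\te_j\le\ka/2$, and is $O(\exp(-L\sum_j\cosh\re\te_j))$ there for every $L$.

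Since $\ka\le\pi/3$, an example is $\Psi_0=\prod_j\exp(-\cosh(5(\te_j+i\ka/2)/4))$. The class $\cA$ is stable under $U(x)$ and under multiplication by exponentials $e^{c\te_j}$, $c\in\C$. Hence it is dense in $\cH$.

For $\Psi\in\cA$ and $\xi\in\cE_+$, we define $\Theta(\xi)\Psi\in\cD^\infty$ as follows. We apply \eqref{D} formally to $u(\ba)=|\ba\ra$ and integrate against $\Psi(\ba)$. In each fusion term we then substitute $\te_j\to\te_j-i\ka$, so that all kets have real rapidities. The zeros of $\Psi$ cancel the poles of $S_j$. In the same way $\tilde D_\xi$ defines $\tilde\Theta(\xi)$.

We have the identity
\be
p_1(\te+i\ka b)+p_b(\te-i\ka)=p_{b+1}(\te),\qquad p_N\equiv0 .
\ee
It shows that conjugation of $\Theta(\xi)$ or $\tilde\Theta(\xi)$ by $U(-x)$ replaces $\xi$ by $\xi e^{-ip_1\cdot x}$. The same is true for $D_\xi$ and $\tilde D_\xi$ under $D\to e^{iP\cdot x}De^{-iP\cdot x}$.

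For $w\in\cD^\infty$, let $u_w(\ba)\equiv\la w|V_\nu|\ba\ra$. By \eqref{Vb}, this function is locally square-integrable.

\begin{proposition}\label{Prop:one}
Letting $\Phi\in\cA$, the function $u_\Phi$ is holomorphic in $\te_1$ and bounded on the set \eqref{tube}. For all $\xi\in\cE_+$ we have
\be\label{one}
D_\xi u_\Phi=u_{\tilde\Theta(\xi^*)\Phi},\qquad\tilde D_{\xi}u_\Phi=u_{\Theta(\xi^*)\Phi}.
\ee
\end{proposition}

\begin{proof}
For continuous $v\in\fh$ of compact support, the multiplier $y_s(\zeta)=\exp\la v,v(Y_s(\zeta))\ra$ is entire and admissible. For $\Psi\in\cD_0$ we clearly have
\be\label{test}
\la\Exp\,v,Z_\nu\Psi\ra=\int d\ba\,\Psi(\ba)\cF_\nu^y(\ba).
\ee
By Theorem \ref{Thm:bound} and Proposition \ref{Prop:reg}, this extends to all functions $\Psi$ that decay faster than any exponential. These vectors $\Exp\,v$ are total, so we can use \eqref{test} to identify vectors in the auxiliary Fock space.

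\emph{Step 1.} Let $\Gamma_I$ be the line $\R-i(\ka+3\ep)$ if $M_I$ is highest, $\R+i\ep$ if it is lowest, and $\R-3i\ep$ otherwise. For $\te\in\Gamma_I$, all heights in $M_I(\te)$ lie in
\be\label{low}
[-\pi/2+\ep,\pi/2-\ka-3\ep].
\ee
Because of the factors $\Delta$, we can shift contours in each term of \eqref{test} separately. Taking $\Phi$ to have fixed species, we get
\be\label{ZPhi}
Z_\nu\Phi=\sum_{|I_j|=a_j}\prod_jc_{a_j}\nu_{I_j}\int_{\Gamma_{I_1}\times\cdots\times\Gamma_{I_m}}d^m\te\,\Phi\cdot[M_{I_1}(\te_1),\ldots,M_{I_m}(\te_m)] .
\ee
The adjoint monomials have heights in $[\pi/2+\ka+3\ep,3\pi/2-\ep]$. Pairing with their product therefore defines an admissible multiplier $y$, with bounds that are uniform on the contours.

By \eqref{ZZ} and \eqref{list}, the function $u_\Phi$ is thus an absolutely convergent integral of functions $\cF^y_\nu$ with such multipliers. The first assertion now follows from Proposition~\ref{Prop:reg}.

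\emph{Step 2.} Let $\xi\in\cE$, and put $\tilde\La_s\equiv M_{\{s\}^c}$ and $\tilde\Gamma_s\equiv\R+i(\pi-\ka s-\ep)$. For $\te\in\tilde\Gamma_s$, the heights in $\tilde\La_s(\te)$ lie in $[\pi/2-\ka-\ep,\pi/2-\ep]$, above those in \eqref{low}. We claim that $Z_\nu\tilde\Theta(\xi^*)\Phi$ is obtained from \eqref{ZPhi} by the replacement
\be\label{insert}
[M_{I_1},\ldots,M_{I_m}]\ \to\ \sum_{s=1}^Nc_1\bar\nu_s\int_{\tilde\Gamma_s}d\te\,\xi^*(\te)\,[\tilde\La_s(\te),M_{I_1},\ldots,M_{I_m}] .
\ee
To see this, we pair the resulting vector with $\Exp\,v$. We first raise each $\tilde\Gamma_s$ by $\ka+2\ep$, and then return the $\te_j$ to the real axis. Throughout, the heights in $\tilde\La_s$ exceed those in the $M_{I_j}$ by an amount in $(0,2\pi)$, so no pole is met.

The contours for $\te$ are now those of the charge conjugate of Lemma \ref{Lem:shift}, and we obtain $\int d\ba\,\Phi\,\tilde D_{\xi^*}\cF_\nu^y$. By Proposition \ref{Prop:reg} we may shift $\te_j\to\te_j-i\ka$ in the fusion terms. The result is the right-hand side of \eqref{test} for $\Psi=\tilde\Theta(\xi^*)\Phi$, which proves the claim.

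\emph{Step 3.} We pair the vector of Step 2 with $Z^\eta_\nu(\ba)$ and let $\eta\downarrow0$. By \eqref{Mstar} we have $\tilde\La_s(\te)^*=\La_s(\bar\te+i\pi)$. The map $\te\mapsto\bar\te+i\pi$ takes $\tilde\Gamma_s$ to $\R+i(\ka s+\ep)$, and $\overline{\xi^*(\te)}=\xi(\bar\te+i\pi)$. Hence the $\te$-integrals become the left-hand side of \eqref{shift}, with the multiplier $y$ of Step 1. Lemma \ref{Lem:shift} yields the first identity \eqref{one} for $\xi\in\cE$.

A function in $\cE_+$ is the limit of its convolutions with narrow Gaussians. These belong to $\cE$, and they converge uniformly on $0\le\im\te\le\pi$ with any exponential weight. So the identity extends to $\cE_+$. The second identity is its charge conjugate.
\end{proof}

For $\nu=\nu^0$ the function $u_\Phi$ is the conjugate wave function of $\Phi$. Taking $\Phi=\Omega$, and then $\Phi$ in $\cH_1$, we read off from \eqref{one} that
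\be\label{gam}
\gamma_{N-1}=1,\qquad\gamma_b=\gamma_{N-1-b},\quad1\le b\le N-2 .
\ee

\begin{proposition}\label{Prop:two}
Let $T=V_\nu(f)V_{\nu'}(g)$, with $\nu,\nu'\in X_1$ and $f,g\in C_c^\infty({\cal W})$. Then we have
\be\label{two}
\la\Phi,T\Theta(\xi)\Psi\ra=\la\tilde\Theta(\xi^*)\Phi,T\Psi\ra,\qquad\Phi,\Psi\in\cA,\quad\xi\in\cE .
\ee
\end{proposition}

\begin{proof}
Put $u(\ba)=\la V_\nu(\bar f)\Phi|\ba\ra$ and $u'(\ba)=\la V_{\nu'}(g)\Psi|\ba\ra$. Then
\be
u(\ba)=\int dx\,f(x)e^{-iP(\ba)\cdot x}u_{U(-x)\Phi}(\ba).
\ee
On the set \eqref{tube} the exponential is bounded by $1$. The last factor and its $x$-derivatives are bounded there, uniformly for $x\in\supp f$. Moreover, $|P^0(\ba)|$ is at least $\cos\ka$ times the energy at the real parts of the rapidities. Integrating by parts in $x^0$, we see that $u$ decays on \eqref{tube} faster than any power of the energy. The same holds for $u'$.

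We apply \eqref{one} to $U(-x)\Phi$ and $\xi e^{-ip_1\cdot x}\in\cE_+$, and integrate over $x$. Treating $u'$ in the same way, we find that \eqref{two} is equivalent to
\be\label{adj}
\sum_n\frac1{n!}\int d\ba\,u\,\overline{\tilde D_{\xi^*}u'}=\sum_n\frac1{n!}\int d\ba\,(D_\xi u)\,\overline{u'} .
\ee
By \eqref{ex}, we may replace each sum over $j$ by $n$ times its first term.

The direct and contact terms are bounded by $C(n+1)^{1/2}$ as operators on $n$-particle functions, so their series converge absolutely. Since $\overline{\xi^*(\te)}=\xi(\te+i\pi)$ for real $\te$ and $\gamma_{N-1}=1$, the direct term on either side of \eqref{adj} equals the contact term on the other side.

The fusion terms can be compared for each $n$ separately. Suppressing the other variables, the right-hand side contains
\be
\gamma_b\int_\R d\te\,\xi(\te+i\ka(b+1))\,u(b+1,\te+i\ka)\,\overline{u'(b,\te)} ,
\ee
and the left-hand side contains
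\be
\gamma_{N-1-b}\int_\R d\te\,\xi(\te+i\ka b)\,u(b+1,\te)\,\overline{u'(b,\te+i\ka)} .
\ee
These agree by \eqref{gam} and a shift of the contour by $i\ka$.
\end{proof}

The relation \eqref{two} is linear in the product $\xi(\te)\Psi(\ba)\overline{\Phi(\ba')}$. It therefore remains valid when this product is multiplied by a Laurent polynomial in $e^\te$, $e^{\te_j}$ and $e^{\te'_i}$. Before the substitution of rapidities, the $j$-th fusion term on the left and the $i$-th one on the right only involve the values
\be\label{kill}
\te=\te_j+i\ka(a_j+1),\qquad\te=\te'_i+i\ka(a'_i-1),
\ee
respectively. So we can remove any fusion term by inserting a factor that vanishes there.

We now fix $\nu,\nu'\in X_1$ and $f,g\in C_c^\infty({\cal W})$ with $\supp f-\supp g\subset{\cal W}$, and we set
\be
{\cal C}\equiv[V_\nu(f),V_{\nu'}(g)].
\ee

\begin{lemma}\label{Lem:vac}
We have $\la\Omega|{\cal C}|\ba\ra=0$ whenever all particles in $\ba$ have species $1$.
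\end{lemma}

\begin{proof}
Let $T=V_{\nu'}(g)V_\nu(f)$. For $k\ge0$ and $\psi_1,\ldots,\psi_k\in\cE$, consider the wave function of species $1$ given by
\be
\Psi(\te_1,\ldots,\te_k)=\prod_{i<j}(1-e^{\te_j-\te_i+2i\ka})\prod_j\psi_j(\te_j).
\ee
These vectors are total in the subspace of $k$ particles of species $1$.

We use \eqref{two} to cross the particles one at a time. In step $j$, the particles $i<j$ are outgoing, with species $N-1$ and $\te_i=\te_i'+i\pi$. The moving particle is $\te=\te_j$. There are no contact terms, and by \eqref{kill} the first product in $\Psi$ removes all fusion terms.

What remains is an equality of direct terms. Since $T$ and $T^*$ act on $\cD^\infty$ and $\cA$ is dense, it extends from $\cA$ to all spectator wave functions that decay faster than any exponential, first on one side and then on the other. After $k$ steps we obtain
\be\label{kcross}
\la\Omega,T\Psi\ra=\int d^k\te\,\Psi(\te_1+i\pi,\ldots,\te_k+i\pi)\,\la\bar\alpha_k,\ldots,\bar\alpha_1|T\Omega\ra,\qquad\alpha_j=(1,\te_j).
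\ee

Next, let $w_\beta$ be the vector $T\Omega$ boosted by the rapidity $\beta$, and let $L_\beta$ be the Lorentz matrix. Then
\be
w_\beta=\int dx\,dx'\,g(x')f(x)\,U(L_\beta x')V_{\nu'}U(L_\beta(x-x'))V_\nu\Omega .
\ee
Both $x'$ and $x-x'$ lie in ${\cal W}$. Hence the two translations extend to contractions for $0\le\im\beta\le\pi$, which are strongly continuous on this strip and holomorphic inside. Integrating by parts in $x'$ and $x-x'$, we can place any power of $(1+H)^{-1}$ next to them, with coefficients that are entire in $\beta$. By Theorem \ref{Thm:bound}, $w_\beta$ has a continuous extension to the strip, holomorphic inside. Since $L_{i\pi}=-1$ and $JU(x)J=U(-x)$, it follows from \eqref{ZZ} that
\be\label{wpi}
w_{i\pi}=JV_{\nu'}(\bar g)V_\nu(\bar f)\Omega .
\ee

The integral
\be
\int d^k\te\,\Psi(\te_1+i\pi-\beta,\ldots,\te_k+i\pi-\beta)\,\la\bar\alpha_k,\ldots,\bar\alpha_1|w_\beta\ra
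\ee
is constant for real $\beta$, and hence on the whole strip. At $\beta=0$ it equals $\la\Omega,V_{\nu'}(g)V_\nu(f)\Psi\ra$ by \eqref{kcross}. At $\beta=i\pi$ it equals $\la\Omega,V_\nu(f)V_{\nu'}(g)\Psi\ra$ by \eqref{wpi}.
\end{proof}

\begin{theorem}\label{Thm:loc}
Letting $\nu,\nu'\in X$, and letting $f$ and $g$ be Schwartz functions with spacelike separated supports, we have $[V_\nu(f),V_{\nu'}(g)]=0$ on $\cD^\infty$.
\end{theorem}

\begin{proof}
We first prove ${\cal C}=0$. Note that ${\cal C}$ satisfies \eqref{two}. By a \emph{sector} we mean the subspace of $\cH$ with a given multiset of species.

\emph{Step 1.} We show that $\la\Omega|{\cal C}|\ba\ra$ vanishes in every sector. We use induction on $\sum_ja_j$ and, for a fixed sum, downward induction on the number of particles. By Lemma \ref{Lem:vac} we need only consider a sector containing a species $b+1\ge2$. Replace one such particle by one of species $b$, put it first, and take $\Psi\in\cA$ with the resulting species. We use \eqref{two} with $\Phi=\Omega$.

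On the left of \eqref{two}, the direct term has the same sum of species and one more particle, while the contact terms have a smaller sum. So both vanish. If we remove all fusion terms, we find that
\be
\prod_{j:\,a_j\le N-2}\big(1-e^{\te_j-\te'-i\pi+i\ka(a_j+1)}\big)\cdot\la(N-1,\te')|{\cal C}|\ba\ra=0
\ee
as a distribution. Here we have used the density of $\cA$ as in the proof of Lemma \ref{Lem:vac}. The product has no real zeros. Hence the right-hand side of \eqref{two} vanishes for all $\Psi$ with these species.

We now remove all fusion terms except the one with $j=1$. It follows that $\la\Omega|{\cal C}|(b+1,\te_1),\alpha_2,\ldots\ra$ integrates to zero against a function that is nonzero almost everywhere. This function may still be multiplied by arbitrary factors $e^{i\lambda_j\te_j}$. By uniqueness of the Fourier transform, the matrix element vanishes.

\emph{Step 2.} We show that $\la\ba'|{\cal C}=0$ in every sector, by induction on the weight $\sum_i\bar a'_i$. Weight zero is covered by Step 1. Let $\Phi\in\cA$ have the largest weight treated so far. The left-hand side of \eqref{two} vanishes, so $\tilde\Theta(\xi^*)\Phi$ is orthogonal to ${\cal C}\Psi$ for all $\Psi\in\cA$.

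The contact terms have smaller weight and drop out. Removing all fusion terms and arguing as before, we see that ${\cal C}\Psi$ has no component in the sector of the direct term. Keeping only the first fusion term, we then get the same for its sector. Every sector of the next weight arises in one of these two ways, namely by adding a particle of species $N-1$ or by lowering one species by $1$. This completes the induction, and so ${\cal C}=0$.

\emph{Step 3.} By continuity, partitions of unity and translations, the theorem for $\nu,\nu'\in X_1$ reduces to the case just treated. Finally, the matrix elements of the commutator are holomorphic in $\nu$ and $\nu'$ by Theorem \ref{Thm:bound}, and $X_1$ is a set of uniqueness in $X$.
\end{proof}

\section{Factorized scattering}\label{Sec5}

Fix $\nu\in X_1$ such that $e_a(\nu)\ne0$ for all $a$, for instance $\nu=(1,\ldots,1)$. With $\omega=e^{2i\ka}$, we introduce the local fields
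\be
\varphi_a\equiv\frac1N\sum_{k=0}^{N-1}\omega^{ka}V_{\omega^k\nu} .
\ee
By \eqref{cF} and \eqref{cross}, the field $\varphi_a$ raises the charge $\sum_ja_j\in\Z/N\Z$ by $a$.

We have $|\sin(x+y)|<|\sin x|+|\sin y|$ when $\sin x\sin y\ne0$. Thus two or more particles with total charge $a$ have a total mass exceeding $m_a$. The mass shell $m_a$ is therefore isolated in the subspace of charge $a$.

Let $\psi\in C_c^\infty(\R)$ be a one-particle wave function of species $a$. Write $\hat f(p)=\int dx\,f(x)e^{ip\cdot x}$ and $E_a(p^1)=(m_a^2+(p^1)^2)^{1/2}$. We choose $\hat f\in C_c^\infty(\R^2)$ such that
\be
c_ae_{\bar a}(\nu)\hat f(p_a(\te))=\psi(\te),
\ee
and such that $\supp\hat f$ meets the spectrum in charge $a$ only in the mass shell. We can also arrange that the velocities $E_a'(p^1)$, $p\in\supp\hat f$, lie as close to $\tanh(\supp\psi)$ as we wish. Now set
\be
b_\tau(\psi)\equiv\varphi_a(f_\tau),\qquad\hat f_\tau(p)\equiv\hat f(p)e^{i\tau(p^0-E_a(p^1))} .
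\ee
Then $b_\tau(\psi)\Omega=\psi$ for all $\tau$.

We shall invoke the Haag-Ruelle theorem in Hepp's form \cite{He65}. It concerns operators of this kind that are built from local tempered fields, create $\tau$-independent one-particle vectors from $\Omega$, and have disjoint sets of velocities. It states that $b_\tau(\psi_1)\cdots b_\tau(\psi_n)\Omega$ converges faster than any power of $1/|\tau|$ as $\tau\to\mp\infty$, and that the limits $(\psi_1\times\cdots\times\psi_n)_{\rm in/out}$ do not depend on the order of the factors. We write $\psi\succ\psi'$ if the support of $\psi$ lies strictly to the right of that of $\psi'$.

\begin{theorem}\label{Thm:scat}
Letting $\psi_1\succ\cdots\succ\psi_n$ be wave functions of arbitrary species, we have
\be\label{inout}
(\psi_1\times\cdots\times\psi_n)_{\rm in}=\psi_1\otimes\cdots\otimes\psi_n,\qquad(\psi_1\times\cdots\times\psi_n)_{\rm out}=\psi_n\otimes\cdots\otimes\psi_1 .
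\ee
Consequently the incoming and the outgoing states are total in $\cH$, and the S-matrix is multiplication by $\prod_{i<j}S_{a_ia_j}(|\te_i-\te_j|)$.
\end{theorem}

\begin{proof}
We prove the first formula by induction on $n$. Put $\Psi=\psi_1\otimes\cdots\otimes\psi_{n-1}\in\cD_0$, and let $\psi_n$ have species $a$. All vectors involved have bounded energy, and on such vectors $b_\tau(\psi_n)$ grows at most polynomially in $\tau$. By the induction assumption, $b_\tau(\psi_n)\Psi$ therefore converges to the left-hand side. It suffices to compute the limit of $\la\Phi,b_\tau(\psi_n)\Psi\ra$ for $\Phi\in\cD_0$.

We use \eqref{cross}. The $\tau$-dependent factor is $e^{i\tau\chi}$, where $\chi=q^0-E_a(q^1)$ and $q=P(\ba')-P(\ba)$ is confined to $\supp\hat f$. Consider a term in which some incoming particle $\alpha_j$ is not matched. Its velocity exceeds $E_a'(q^1)$, so that
\be
\partial\chi/\partial\te_j=-m_{a_j}\cosh\te_j\,(\tanh\te_j-E_a'(q^1))<0 .
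\ee
Locally, the kernel is either smooth in $\te_j$, or it is a smooth function of $\te_j$ times $1/(\te_i'-\te_j-i0)$.

In the first case the $\te_j$-integral decays rapidly by non-stationary phase. In the second case we take $t=\chi(\te_j)-\chi(\te_i')$ as integration variable, where $\chi$ is viewed as a function of its $j$-th incoming rapidity. We get the integral of $e^{i\tau t}/(t-i0)$ against a test function, which decays rapidly as $\tau\to-\infty$. These estimates also hold for derivatives in the other variables, so the term tends to zero.

In the remaining terms all incoming particles are matched. The unmatched outgoing particles have charge $a$ and total momentum in $\supp\hat f$. Hence there is just one of them, it has species $a$, and $\chi=0$. The sum of these terms is $\la\Phi,\Psi\otimes\psi_n\ra$, as claimed.

For $\tau\to+\infty$ we add the particles in order of increasing velocity. This reverses the signs of both $\tau$ and $\partial\chi/\partial\te_j$, and gives the second formula. The ordered products are total in $\cH$, and the S-matrix follows from \eqref{ex}.
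\end{proof}

The spectrum condition and the uniqueness of the vacuum are evident from the definition of $U$. Theorem \ref{Thm:scat} shows that $\Omega$ is cyclic for the fields. Combining this with Corollary \ref{Cor:series} and Theorem \ref{Thm:loc}, we arrive at the result announced in the introduction.

\begin{theorem}
For all $N\ge3$ and $B\in(0,1)$, the fields $V_\nu$, $\nu\in X$, satisfy the Wightman axioms on the domain $\cD^\infty$, and they obey the energy bounds \eqref{Hb}. Their Wightman functions are given by the convergent series \eqref{series}. The theory is asymptotically complete, its particles have the masses $m_1,\ldots,m_{N-1}$, and its S-matrix is the affine Toda S-matrix \eqref{Sab}.
\end{theorem}

\appendix

\section{Cutoff and extrapolation bounds}

Here we collect the three estimates used in the proof of Theorem \ref{Thm:bound}.

\begin{lemma}\label{Lem:A1}
Letting $t\in\R^{N-1}$ and $0<\sigma\le1$, there is a vector $\phi_\sigma\in\fh$ satisfying \eqref{phib} such that the multiplier \eqref{ycut} equals $\exp(-\la\phi_\sigma,v(Y_s(\zeta))\ra)$ for $|\im\zeta|<\pi/2$.
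\end{lemma}

\begin{proof}
For $|\im\zeta|\le\pi$ we have $\re\cosh(\zeta/4)\ge\cosh(\re\zeta/4)/\sqrt2$. Hence
\be
h_s(\zeta)\equiv\log y_s(\zeta)=\int_0^{t_s}\frac{e^\tau\,d\tau}{e^\tau+\sigma\cosh(\zeta/4)}
\ee
is holomorphic in this strip, and
\be\label{hb}
|h_s(\zeta)|\le|t|\min\Big(1,\frac{\sqrt2\,e^{|t|}}{\sigma\cosh(\re\zeta/4)}\Big).
\ee
Write $h_s(\zeta)=\int d\lambda\,k_s(\lambda)e^{-i\lambda\zeta}$, and define $\phi_\sigma$ by $\bar\phi_\sigma=-G^{-1}k$. By \eqref{Gb} and Plancherel's theorem,
\be
\|\phi_\sigma\|^2\le C\int_\R d\lambda\,|k(\lambda)|^2\cosh2\pi\lambda\le C\sum_s\sum_\pm\int_\R d\te\,|h_s(\te\pm i\pi)|^2 .
\ee
The bound \eqref{phib} now follows from \eqref{hb}.
\end{proof}

\begin{lemma}\label{Lem:A2}
Letting $q$ be a complex polynomial of degree at most $D\ge1$, and $\sigma_0>0$, we have
\be
|q(0)|\le3\max\{|q(\sigma)|\mid\sigma_0/4D^2\le\sigma\le\sigma_0\} .
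\ee
\end{lemma}

\begin{proof}
Multiplying by a phase and taking the real part, we may assume that $q$ is real. An affine map takes the interval to $[-1,1]$, and it takes $0$ to $z=(4D^2+1)/(4D^2-1)$. By the extremal property of the Chebyshev polynomials, $|q(0)|$ exceeds the maximum by at most the factor
\be
\big(z+\sqrt{z^2-1}\,\big)^D=\Big(\frac{2D+1}{2D-1}\Big)^D\le3 .
\ee
\end{proof}

\begin{lemma}\label{Lem:A3}
Let $\ell(t)$ be a Laurent polynomial in $e^{t_1},\ldots,e^{t_d}$, and let $A>0$. If $|\ell(t)|\le\exp(A\sum_s\cosh(t_s/8))$ on $\R^d$, then
\be
|\ell(t)|\le\exp\Big(2A\sum_s\cosh(\re t_s/8)\Big),\qquad t\in\C^d .
\ee
\end{lemma}

\begin{proof}
By periodicity we may assume $0\le\im t_s\le2\pi$. There we have
\be
\tfrac12\cosh(\re t_s/8)\le\re\cosh((t_s-i\pi)/8)\le\cosh(\re t_s/8).
\ee
Therefore the function $\ell(t)\exp(-2A\sum_s\cosh((t_s-i\pi)/8))$ is bounded on this product of strips. Its modulus is at most $1$ when all $\im t_s$ belong to $\{0,2\pi\}$. By the Phragm\'en-Lindel\"of principle, applied in one variable at a time, it is at most $1$ throughout.
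\end{proof}

\begin{thebibliography}{AKOS96}

\bibitem[AL17]{AL17} S.~Alazzawi and G.~Lechner, \emph{Inverse scattering and local observable algebras in integrable quantum field theories}, Comm. Math. Phys. {\bf 354} (2017), 913--956.

\bibitem[AFZ79]{AFZ79} A.~E.~Arinshtein, V.~A.~Fateyev and A.~B.~Zamolodchikov, \emph{Quantum S-matrix of the $(1+1)$-dimensional Todd chain}, Phys. Lett. B {\bf 87} (1979), 389--392.

\bibitem[AKOS96]{AKOS96} H.~Awata, H.~Kubo, S.~Odake and J.~Shiraishi, \emph{Quantum $W_N$ algebras and Macdonald polynomials}, Comm. Math. Phys. {\bf 179} (1996), 401--416.

\bibitem[BFK06]{BFK06} H.~Babujian, A.~Foerster and M.~Karowski, \emph{Exact form factors in integrable quantum field theories: the scaling $Z(N)$-Ising model}, Nucl. Phys. B {\bf 736} (2006), 169--198.

\bibitem[BK03]{BK03} H.~Babujian and M.~Karowski, \emph{Exact form factors for the scaling $Z_N$-Ising and the affine $A_{N-1}$-Toda quantum field theories}, Phys. Lett. B {\bf 575} (2003), 144--150.

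\bibitem[BW75]{BW75} J.~J.~Bisognano and E.~H.~Wichmann, \emph{On the duality condition for a Hermitian scalar field}, J. Math. Phys. {\bf 16} (1975), 985--1007.

\bibitem[BC19]{BC19} H.~Bostelmann and D.~Cadamuro, \emph{Towards an explicit construction of local observables in integrable quantum field theories}, Ann. Henri Poincar\'e {\bf 20} (2019), 3889--3926.

\bibitem[BCDS90]{BCDS90} H.~W.~Braden, E.~Corrigan, P.~E.~Dorey and R.~Sasaki, \emph{Affine Toda field theory and exact S-matrices}, Nucl. Phys. B {\bf 338} (1990), 689--746.

\bibitem[BL98]{BL98} V.~Brazhnikov and S.~Lukyanov, \emph{Angular quantization and form factors in massive integrable models}, Nucl. Phys. B {\bf 512} (1998), 616--636.

\bibitem[CT15]{CT15} D.~Cadamuro and Y.~Tanimoto, \emph{Wedge-local fields in integrable models with bound states}, Comm. Math. Phys. {\bf 340} (2015), 661--697.

\bibitem[CT17]{CT17} D.~Cadamuro and Y.~Tanimoto, \emph{Wedge-local fields in integrable models with bound states II. Diagonal S-matrix}, Ann. Henri Poincar\'e {\bf 18} (2017), 233--279.

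\bibitem[CoT78]{CoT78} S.~Coleman and H.~J.~Thun, \emph{On the prosaic origin of the double poles in the sine-Gordon S-matrix}, Comm. Math. Phys. {\bf 61} (1978), 31--39.

\bibitem[FF96]{FF96} B.~Feigin and E.~Frenkel, \emph{Quantum $W$-algebras and elliptic algebras}, Comm. Math. Phys. {\bf 178} (1996), 653--678.

\bibitem[FH81]{FH81} K.~Fredenhagen and J.~Hertel, \emph{Local algebras of observables and pointlike localized fields}, Comm. Math. Phys. {\bf 80} (1981), 555--561.

\bibitem[HR19]{HR19} M.~Halln\"as and S.~Ruijsenaars, \emph{Joint eigenfunctions for the relativistic Calogero-Moser Hamiltonians of hyperbolic type. III. Factorized asymptotics}, arXiv preprint, May 2019.

\bibitem[He65]{He65} K.~Hepp, \emph{On the connection between the LSZ and Wightman quantum field theory}, Comm. Math. Phys. {\bf 1} (1965), 95--111.

\bibitem[Ko23]{Ko23} K.~K.~Kozlowski, \emph{On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in $1+1$ dimensions}, Invent. Math. {\bf 233} (2023), 725--827.

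\bibitem[KS25a]{KS25a} K.~K.~Kozlowski and A.~Simon, \emph{On multipoint correlation functions in the Sinh-Gordon $1+1$ dimensional quantum field theory}, arXiv:2502.03894.

\bibitem[KS25b]{KS25b} K.~K.~Kozlowski and A.~Simon, \emph{Wightman axiomatics of the bootstrap construction of the $1+1$ dimensional Sinh-Gordon model}, arXiv:2511.10800.

\bibitem[Le08]{Le08} G.~Lechner, \emph{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. {\bf 277} (2008), 821--860.

\bibitem[Lu95]{Lu95} S.~Lukyanov, \emph{Free field representation for massive integrable models}, Comm. Math. Phys. {\bf 167} (1995), 183--226.

\bibitem[Lu97]{Lu97} S.~Lukyanov, \emph{Form-factors of exponential fields in the affine $A^{(1)}_{N-1}$ Toda model}, Phys. Lett. B {\bf 408} (1997), 192--200.

\bibitem[Sm92]{Sm92} F.~A.~Smirnov, \emph{Form factors in completely integrable models of quantum field theory}, World Scientific, Singapore, 1992.

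\end{thebibliography}

\end{document}
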